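\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath, amsthm, amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{hyp}{Hypothesis}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\abs}[1]{\left\vert#1\right\vert}

\title{Critical mass and self-similar growth for
  coagulation-fragmentation equations with or without detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We consider discrete and continuous coagulation-fragmentation
  equations whose coagulation kernel behaves like
  $x^\lambda+y^\lambda$, $0<\lambda<1$, and in which large clusters
  shed small fragments. We show that there is an explicit critical
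  mass $\rho_s$ such that every solution of mass $\rho$ ends up with
  mass $\min\{\rho,\rho_s\}$ at bounded sizes, and that the excess
  converges, on the size scale $t^{1/(1-\lambda)}$, to a universal
  self-similar profile. Neither detailed balance nor any moment of
  order greater than one is assumed. When detailed balance holds, this
  describes the part of a supercritical solution which is lost in the
  weak limit, and identifies the limiting equilibrium of the
  continuous equation. Our proof is based on a differential inequality
  of Burgers type for the mass below a given size.
\end{abstract}

\section{Introduction}

Coagulation-fragmentation equations describe a population of clusters
which merge in pairs and split in two; a general account can be found
in \cite{BLL19}. In the discrete version, the density $c_j(t)$ of
clusters of size $j\geq1$ obeys
\begin{equation}
  \label{eq:DCF}
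  \frac{d}{dt} c_j
  = \frac12 \sum_{k=1}^{j-1} W_{j-k,k} - \sum_{k=1}^\infty W_{j,k},
  \qquad
  W_{i,j} := a_{i,j}c_ic_j - b_{i,j}c_{i+j},
\end{equation}
with symmetric nonnegative coefficients $a_{i,j}$, $b_{i,j}$. In the
continuous version sizes range over $(0,\infty)$ and the sums become
integrals. We treat both at once by writing $f_t(dx)$ for the size
distribution, so that $f_t=\sum_i c_i(t)\delta_i$ in the discrete case.
The \emph{mass} $\rho:=\int x\,f_t(dx)$ does not depend on time.

As a model of condensation, these equations are expected to have a
\emph{critical mass} $\rho_s$ which separates two regimes:
\begin{itemize}
\item If $\rho\leq\rho_s$, all the mass remains in clusters of bounded
  size, which represent the vapor.
\item If $\rho>\rho_s$, the vapor saturates at mass $\rho_s$. The rest
  goes into clusters which grow without bound, and which represent the
  new phase.
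\end{itemize}
This dichotomy was established for the Becker-Döring equations in
\cite{BCP86,BC88} and for generalized Becker-Döring equations in
\cite{CdC94}. Cañizo \cite{C07} proved it for the full system
\eqref{eq:DCF}, for initial data with a finite moment of a suitable
order greater than one. The model example in that paper is, up to a
change of the time unit,
\begin{equation}
  \label{eq:example}
  a_{i,j}=i^\lambda+j^\lambda,
  \qquad
  b_{i,j}=a_{i,j}\exp\big(\sigma((i+j)^\mu-i^\mu-j^\mu)\big),
\end{equation}
with $\sigma>0$ and $0<\mu<1$. Rates of convergence below the critical
mass were given in \cite{C07} and improved in \cite{CEL17}.

These results leave three questions unanswered. The first is what the
new phase looks like, as they only say that the excess mass leaves
every bounded set of sizes. For the Becker-Döring equations its
evolution is linked to the Lifshitz-Slyozov-Wagner model \cite{N03},
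and self-similarity has been proved for a related model in \cite{PN23},
but in those equations large clusters cannot merge with each other. The
second question, pointed out in \cite{C07}, concerns the continuous
equation: weak convergence to some equilibrium is known \cite{LM03},
but not to which one. The third is whether the transition depends on
the condition of \emph{detailed balance}, on which all the above works
rely. Without it, convergence to equilibrium is known in perturbative
regimes \cite{FM04,BT26}, and a transition has been found by generating
function methods in solvable models with constant rates
\cite{KR96,MKB98}.

In this paper we answer the three questions for kernels which behave
like $x^\lambda+y^\lambda$ at large sizes. On the fragmentation we only
ask that a large cluster of size $x$ lose mass in small pieces at a
rate asymptotic to $\rho_s x^\lambda$; this \emph{defines} $\rho_s$.
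Besides \eqref{eq:example} and its continuous version, this allows for
instance models in which a cluster can only emit monomers, for which
there is no detailed balance. We show the following:

\begin{thm}
  \label{thm:main}
  Let $0<\lambda<1$, assume hypotheses \ref{hyp:coag} and
  \ref{hyp:frag} below, and let $f$ be any solution of mass $\rho>0$.
  \begin{itemize}
  \item The mass at bounded sizes tends to $\min\{\rho,\rho_s\}$:
    \begin{equation}
      \label{eq:main1}
      \lim_{R\to\infty}\limsup_{t\to\infty}
      \abs{\int_{x\leq R} x\,f_t(dx)-\min\{\rho,\rho_s\}}=0.
    \end{equation}
  \item If $m:=\rho-\rho_s>0$, then for every bounded continuous
    function $\varphi$ on $[0,\infty)$,
    \begin{equation}
      \label{eq:main2}
      \lim_{t\to\infty}
      \int \varphi\Big(\frac{x}{(mt)^{1/(1-\lambda)}}\Big)\,x\,f_t(dx)
      = \rho_s\,\varphi(0)+m\int\varphi\,d\nu_*.
    \end{equation}
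    Here $\nu_*$ is a probability measure on $(0,\infty)$ which depends
    only on $\lambda$. It is the mass distribution of a self-similar
    solution of Smoluchowski's coagulation equation with kernel
    $x^\lambda+y^\lambda$.
  \end{itemize}
\end{thm}

Thus the new phase remembers the initial data and the fragmentation
coefficients only through the number $m$. With detailed balance one can
also say how the remaining mass is distributed, both in the discrete
and in the continuous case:

\begin{thm}
  \label{thm:db}
  Let $0<\lambda<1$, assume hypotheses \ref{hyp:coag} and \ref{hyp:db},
  and let $f$ be a solution of mass $\rho>0$ which satisfies the free
  energy inequality \eqref{eq:H}. Then theorem \ref{thm:main} applies,
  with $\rho_s$ equal to the largest mass of a detailed balance
  equilibrium, and $f_t$ converges in $L^1$ to the equilibrium $f^{eq}$
  of mass $\min\{\rho,\rho_s\}$. If $\rho\leq\rho_s$, then also
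  $\int x\abs{f_t-f^{eq}}dx\to0$.
\end{thm}

In section \ref{sec:other} we consider the discrete equations with
detailed balance for more general kernels, comparable to
$(i+j)^\lambda$ with $0\leq\lambda<1$. We prove that the excess mass
still lives on the scale $t^{1/(1-\lambda)}$ and that all its scaling
limits solve Smoluchowski's equation. This also gives \eqref{eq:main2}
for the example \eqref{eq:example} with $\lambda=0$.

Let us point out what is not proved here. The convergence in
\eqref{eq:main2} is weak, and we give no rate for it. For the general
kernels of section \ref{sec:other} we do not show that the scaling
limit is unique. Without detailed balance we make no claim that the
distribution of small clusters converges, only that its total mass does.

The idea of the proof is as follows. Let $G(x,t)$ be the mass in
clusters smaller than $x$. A large cluster of size $x$ absorbs this
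mass at a rate close to $x^\lambda G$, and evaporates at the rate
$x^\lambda\rho_s$. Hence $G$ should behave roughly like a solution of
\begin{equation*}
  \partial_t G+x^\lambda(G-\rho_s)\,\partial_xG=0 .
\end{equation*}
As $G$ increases with $x$, it spreads as a rarefaction wave. Values
below $\rho_s$ travel towards small sizes, and values above $\rho_s$
travel to sizes of order $t^{1/(1-\lambda)}$. We make this precise by
using the Bernstein transform as a smooth version of $G$. This
transform is a standard tool for solvable kernels \cite{MP04,TV22}; in
our case it gives differential inequalities, which are enough for the
purpose. On the scale $t^{1/(1-\lambda)}$, evaporation is then exactly
compensated by the absorption of saturated vapor, and only coagulation
remains.

To conclude we need to know that Smoluchowski's equation has only one
solution of unit mass which starts from size zero. Self-similar
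solutions were constructed in \cite{FL05,EMR05} and studied for our
kernel in \cite{FL06,CM11}. The uniqueness and convergence results we
know of concern solvable kernels \cite{MP04}, perturbations of the
constant kernel \cite{NTV16,CT21} and inverse power kernels \cite{L18},
apart from the partial uniqueness result in \cite{CM11}. We therefore
include a proof, which is based on a maximum principle.

The next section contains definitions and hypotheses. In section
\ref{sec:flux} we prove our basic estimates, and in sections
\ref{sec:critical} and \ref{sec:selfsim} we deduce the two parts of
theorem \ref{thm:main}. The uniqueness result is proved in section
\ref{sec:unique}, and other kernels are treated in section
\ref{sec:other}. Theorem \ref{thm:db} follows from \eqref{eq:main1} by
an entropy argument of a familiar kind, which is given in an appendix
(section \ref{sec:appendix}).

\section{Preliminaries and known results}

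\subsection{Definitions and hypotheses}

The set of sizes is $E=\{1,2,\dots\}$ or $E=(0,\infty)$, and $dx$
denotes the counting or the Lebesgue measure, respectively. We write
$K(x,y)$ for the coagulation kernel, and $F(x,dy)$ for the rate at which
a cluster of size $x$ splits into pieces of sizes $y\leq x/2$ and
$x-y$. For \eqref{eq:DCF} this means that $K(i,j)=a_{i,j}$ and
$F(i,\{j\})=b_{j,i-j}$, with a factor $1/2$ when $j=i/2$. In the
continuous case a fragmentation kernel $b$ gives
$F(x,dy)=b(y,x-y)\,dy$. We set
\begin{equation*}
  B(x):=\int y\,F(x,dy),
  \qquad
  \chi_\varphi(x,y):=\varphi(x+y)-\varphi(x)-\varphi(y),
  \qquad
  \beta:=\frac1{1-\lambda}.
\end{equation*}

\begin{dfn}
  A \emph{solution} is a measurable family $(f_t)_{t\geq0}$ of
  nonnegative measures on $E$, with $\int(1+x)f_t(dx)$ locally bounded
  in $t$, such that
  \begin{multline}
    \label{eq:weak}
    \frac{d}{dt}\int\varphi\,df_t
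    =\frac12\iint K(x,y)\,\chi_\varphi(x,y)\,f_t(dx)f_t(dy)
    \\
    -\iint\chi_\varphi(y,x-y)\,F(x,dy)\,f_t(dx)
  \end{multline}
  holds, in integrated form, for every Lipschitz function $\varphi$ on
  $[0,\infty)$ with $\varphi(0)=0$.
\end{dfn}

\begin{hyp}[Coagulation of large clusters]
  \label{hyp:coag}
  The kernel $K$ is measurable, symmetric, strictly positive and
  bounded on bounded sets, and
  \begin{equation*}
    \frac{K(x,y)}{x^\lambda+y^\lambda}\to1
    \quad\text{ as } x+y\to\infty.
  \end{equation*}
\end{hyp}

\begin{hyp}[Evaporation of large clusters]
  \label{hyp:frag}
  The function $B$ is bounded on bounded sets, and for some
  $0\leq\rho_s<\infty$,
  \begin{equation*}
    \lim_{x\to\infty}\frac{B(x)}{x^\lambda}=\rho_s,
    \qquad
    \lim_{R\to\infty}\limsup_{x\to\infty}
    \frac1{x^\lambda}\int_{y>R}y\,F(x,dy)=0.
  \end{equation*}
\end{hyp}

The following condition is not needed for theorem \ref{thm:main}:

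\begin{hyp}[Detailed balance]
  \label{hyp:db}
  The fragmentation kernel is
  \begin{equation*}
    b(x,y)=K(x,y)\frac{\pi(x)\pi(y)}{\pi(x+y)},
  \end{equation*}
  where $\pi$ is positive and continuous on $[0,\infty)$, and
  $\pi(x-y)/\pi(x)\to1$ as $x\to\infty$ for each $y$. Moreover, there is
  a bounded function $\Pi$ with $\int(1+y)\Pi(y)\,dy<\infty$ such that
  \begin{equation*}
    \frac{\pi(y)\pi(x-y)}{\pi(x)}\leq\Pi(y)
    \quad\text{ for } y\leq x/2.
  \end{equation*}
\end{hyp}

The example \eqref{eq:example} has $\pi(x)=e^{-\sigma x^\mu}$, and one
can take $\Pi=\pi^{2-2^\mu}$. The power laws $\pi(x)=(1+x)^{-\sigma}$
with $\sigma>2$ are also allowed. By dominated convergence, hypotheses
\ref{hyp:coag} and \ref{hyp:db} imply hypothesis \ref{hyp:frag} with
\begin{equation}
  \label{eq:rhos}
  \rho_s=\int x\,\pi(x)\,dx .
\end{equation}

\subsection{Solutions, equilibria and free energy}

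Since $\abs{\chi_\varphi}\leq C\min\{x,y\}$, all terms in
\eqref{eq:weak} are finite under our hypotheses. If \eqref{eq:weak}
holds for bounded $\varphi$, then it holds for all admissible $\varphi$
by truncation. The choice $\varphi(x)=x$ shows that the mass is
conserved. For the existence of solutions we refer to \cite{BC90} in
the discrete case and to \cite{BLL19} in the continuous one. Our
results apply to any solution, and uniqueness plays no role.

Under hypothesis \ref{hyp:db} the functions $z^x\pi(x)$,
$0\leq z\leq1$, are equilibria, and their masses fill the interval
$[0,\rho_s]$. For $z>1$ the mass is infinite, because
$\pi(x+1)/\pi(x)\to1$. For a density $f$, the \emph{free energy} and its
\emph{dissipation rate} are
\begin{equation*}
  \mathcal F(f):=\int\Big(f\log\frac f\pi-f+\pi\Big)dx,
  \qquad
  D(f):=\frac12\iint (I-J)\log\frac IJ\,dx\,dy,
\end{equation*}
where $I:=K(x,y)f(x)f(y)$ and $J:=b(x,y)f(x+y)$. In theorem
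\ref{thm:db} we assume that $f_t$ has a density and that
\begin{equation}
  \label{eq:H}
  \mathcal F(f_t)+\int_0^tD(f_{t'})\,dt'\leq\mathcal F(f_0)<\infty
  \quad\text{ for all } t\geq0.
\end{equation}
This is the inequality form of the H-theorem; see \cite{CdC94,C07} for
the discrete equations and \cite{LM03} for the continuous ones.

\subsection{The Bernstein transform}

Call $e_p(x):=1-e^{-px}$. To a family of measures $f_t$ of finite mass
we associate
\begin{equation}
  \label{eq:transform}
  \phi(p,t):=\int e_p\,df_t,
  \qquad
  g:=\frac\phi p,
  \qquad
  \psi(p,t):=\int x^\lambda e_p(x)\,f_t(dx).
\end{equation}
The function $g$ decreases in $p$ and tends to the total mass as
$p\to0$. It measures the mass at sizes below $1/p$: if the total mass
is $\rho$, then for every $R>0$
\begin{equation}
  \label{eq:g-mass}
  (1-pR)\int_{x\leq R}x\,df_t\leq g(p,t)
  \leq\int_{x\leq R}x\,df_t+\frac{\rho}{pR}.
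\end{equation}
From $0\leq1-e^{-r}-re^{-r}\leq\min\{r,1\}(1-e^{-r})\leq
r^\lambda(1-e^{-r})$, with $r=px$, we obtain
\begin{equation}
  \label{eq:slope}
  0\leq-p^{2-\lambda}\,\partial_pg\leq\psi.
\end{equation}
Since $\chi_{e_p}(x,y)=-e_p(x)e_p(y)$, Smoluchowski's equation with
kernel $x^\lambda+y^\lambda$, which is \eqref{eq:weak} with $F=0$,
becomes
\begin{equation}
  \label{eq:smol}
  \partial_t\phi=-\phi\,\psi .
\end{equation}

\begin{dfn}
  We denote by $\cE$ the set of weakly continuous families
  $(\nu_t)_{t>0}$ of probability measures on $(0,\infty)$ such that the
  transforms of $f_t:=x^{-1}\nu_t$ satisfy \eqref{eq:smol}, and
  $\nu_t\to\delta_0$ weakly as $t\to0$.
\end{dfn}

The following result is proved in section \ref{sec:unique}. The proof
of theorem \ref{thm:main} will show that $\cE$ is not empty.

\begin{prp}
  \label{prp:unique}
  For $0<\lambda<1$ the set $\cE$ has at most one element. This element
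  is self-similar: $\nu_t$ is the image of a fixed measure $\nu_*$ under
  $x\mapsto t^\beta x$.
\end{prp}

\section{Mass flux estimates}
\label{sec:flux}

In sections \ref{sec:flux}--\ref{sec:selfsim}, $f$ is a solution as in
theorem \ref{thm:main}. The next inequality is our main tool. Note that
the behavior of small clusters enters it only through a constant.

\begin{prp}
  \label{prp:flux}
  For every $\eps>0$ there are $p_\eps,C_\eps>0$ such that
  \begin{equation}
    \label{eq:flux}
    \abs{\partial_tg+(g-\rho_s)\psi}\leq\eps\psi+C_\eps\,p
    \quad\text{ for } 0<p\leq p_\eps \text{ and almost all } t.
  \end{equation}
\end{prp}

\begin{proof}
  Taking $\varphi=e_p/p$ in \eqref{eq:weak} gives
  \begin{equation*}
    \partial_tg=-\frac1{2p}\iint K e_p(x)e_p(y)\,df_t\,df_t
    +\int\Big(\int\frac{e_p(y)}{p}\,e_p(x-y)\,F(x,dy)\Big)f_t(dx).
  \end{equation*}
  Fix $\eta>0$. By hypothesis \ref{hyp:coag},
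  $\abs{K-x^\lambda-y^\lambda}\leq\eta(x^\lambda+y^\lambda)+C_\eta$. As
  $\phi\leq\rho p$, the first term differs from $-g\psi$ by at most
  $\eta\rho\psi+C_\eta\rho^2p$.

  In the second term the inner integral is at most
  \begin{equation*}
    B(x)e_p(x)\leq\big((\rho_s+\eta)x^\lambda+C_\eta\big)e_p(x).
  \end{equation*}
  For a lower bound, choose $R$ such that
  $\int_{y\leq R}y\,F(x,dy)\geq(\rho_s-\eta)x^\lambda$ for large $x$.
  For $y\leq R\leq x$ we have $e_p(y)/p\geq(1-pR)y$ and, by concavity,
  $e_p(x-y)\geq(1-R/x)e_p(x)$. Hence, for small $p$ and all $x$, the
  inner integral is at least
  $\big((\rho_s-2\eta)x^\lambda-C_\eta\big)e_p(x)$, with a larger
  $C_\eta$ if necessary. So the second term differs from $\rho_s\psi$ by
  at most $2\eta\psi+C_\eta\rho p$, and we conclude by taking $\eta$
  small.
\end{proof}

We also need to know that mass cannot travel beyond sizes of order
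$t^\beta$. The next lemma is a truncated version of the linear bound on
the moment of order $2-\lambda$ in \cite{C07}. It only uses that
$K\leq C(1+x+y)^\lambda$, and it also holds for $\lambda=0$.

\begin{lem}
  \label{lem:tail}
  There is a function $\omega$, with $\omega(R)\to0$ as $R\to\infty$,
  such that for all large $R$ and all $t\geq0$,
  \begin{equation*}
    \int_{x\geq R}x\,f_t(dx)\leq\omega(R)+C\,t\,R^{\lambda-1}.
  \end{equation*}
\end{lem}

\begin{proof}
  Take $\varphi(x)=x\zeta(x)$, with
  $\zeta(x):=\min\{1,R^{\lambda-1}((1+x)^{1-\lambda}-1)\}$. The function
  $\zeta$ is concave and nondecreasing, and $\zeta(0)=0$. For $x\leq y$,
  \begin{align*}
    0\leq\chi_\varphi(x,y)
    &=x\big(\zeta(x+y)-\zeta(x)\big)+y\big(\zeta(x+y)-\zeta(y)\big)\\
    &\leq2R^{\lambda-1}xy(1+y)^{-\lambda}.
  \end{align*}
  Thus fragmentation can only decrease $\int\varphi\,df_t$, and
  coagulation increases it at a rate of at most $C\rho^2R^{\lambda-1}$.
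  Finally, $\int\varphi\,df_0\to0$ as $R\to\infty$, and
  $\zeta\geq1/2$ on $[R,\infty)$ for large $R$.
\end{proof}

\section{The critical mass}
\label{sec:critical}

Here we prove the first part of theorem \ref{thm:main}, together with a
bound which says that the excess mass does not stay behind the scale
$t^\beta$:

\begin{prp}
  \label{prp:critical}
  Equation \eqref{eq:main1} holds. Moreover, if $\rho>\rho_s$, then for
  every $\eps>0$ there is $P>0$ such that
  \begin{equation}
    \label{eq:escape}
    \limsup_{t\to\infty}g(Pt^{-\beta},t)\leq\rho_s+3\eps.
  \end{equation}
\end{prp}

The transition to large sizes needs a seed, which is provided by the
following lemma. We write
\begin{equation*}
  u(R,t):=\int(x-R)_+\,f_t(dx).
\end{equation*}

\begin{lem}
  \label{lem:seed}
  For every $R>0$ there is a time $t$ with $u(R,t)>0$.
\end{lem}

\begin{proof}
  Otherwise there is a smallest $R$ such that $u(R,\cdot)\equiv0$, and
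  $R>0$ because $\rho>0$. Take $\varphi=(x-R)_+$ in \eqref{eq:weak}. The
  fragmentation term vanishes, so
  $\iint K(x,y)(x+y-R)_+\,df_t\,df_t=0$ for almost all $t$. As $K>0$,
  this gives $u(R/2,\cdot)\equiv0$, a contradiction.
\end{proof}

\begin{proof}[Proof of proposition \ref{prp:critical}]
  We follow $g$ along curves which solve
  $\dot p=\pm\eps p^{2-\lambda}$. On any such curve contained in
  $(0,p_1]$,
  \begin{equation}
    \label{eq:error}
    \int p(t)\,dt\leq\frac1\eps\int_0^{p_1}p^{\lambda-1}dp
    =\frac{p_1^\lambda}{\lambda\eps}.
  \end{equation}
  Given $\eps>0$, we take $p_1\leq p_\eps$ so small that
  $C_\eps p_1^\lambda/(\lambda\eps)\leq\eps$.

  \medskip\noindent
  \textbf{First step: lower bound.} For $T>0$, let
  $\dot p=\eps p^{2-\lambda}$ on $[0,T]$ with $p(T)=p_1$, and call
  $G(t):=g(p(t),t)$. By \eqref{eq:slope} and \eqref{eq:flux},
  \begin{equation*}
    \dot G\geq(\rho_s-2\eps-G)\,\psi-C_\eps p .
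  \end{equation*}
  The first term on the right is nonnegative whenever
  $G\leq\rho_s-2\eps$. With \eqref{eq:error} this gives
  $G(T)\geq\min\{G(0),\rho_s-2\eps\}-\eps$. As $T\to\infty$ we have
  $p(0)\to0$, and hence $G(0)\to\rho$. Therefore
  \begin{equation*}
    \liminf_{T\to\infty}g(p_1,T)\geq\min\{\rho,\rho_s\}-3\eps .
  \end{equation*}
  By \eqref{eq:g-mass} this is the lower bound in \eqref{eq:main1}. The
  upper bound is trivial when $\rho\leq\rho_s$, so from now on
  $m=\rho-\rho_s>0$, and we may assume that $\eps<m$.

  \medskip\noindent
  \textbf{Second step: upper bound.} Take $\varphi=(x-R)_+$ in
  \eqref{eq:weak}, and call $S:=\int_{x>R}x^\lambda\,df_t$. We have
  $0\leq\chi_\varphi\leq\min\{x,y\}$. Also, $\chi_\varphi$ vanishes for
  $x+y\leq R$, and equals $\min\{y,R\}$ for $x>R$. So, for any $\eta>0$
  and all large $R$, the coagulation term is at least
  \begin{equation*}
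    (1-\eta)\iint x^\lambda\chi_\varphi\,df_t\,df_t
    \geq(1-\eta)\,S\int\min\{y,R\}\,df_t=(1-\eta)(\rho-u)S,
  \end{equation*}
  while the fragmentation term is at least $-(\rho_s+\eta)S$. Hence, for
  all large $R$,
  \begin{equation}
    \label{eq:u}
    \partial_tu\geq(m-\eps-u)\,S.
  \end{equation}
  Fix such an $R$. By lemma \ref{lem:seed} and \eqref{eq:u} there is
  $u_0>0$ such that $u\geq u_0$ for all large $t$. By lemma
  \ref{lem:tail} there is then $A$ such that the mass in $(R,At^\beta]$
  is at least $u_0/2$ for large $t$. This gives
  $S\geq u_0A^{\lambda-1}/(2t)$, which is not integrable in time, and
  \eqref{eq:u} implies that
  \begin{equation}
    \label{eq:u-limit}
    \liminf_{t\to\infty}u(R,t)\geq m-\eps .
  \end{equation}
  Since $\int_{x\leq R}x\,df_t\leq\rho-u(R,t)$, this completes the proof
  of \eqref{eq:main1}.

  \medskip\noindent
  \textbf{Third step: speed of escape.} We have
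  $g(p,t)\leq\rho-u(1/p,t)$. Decreasing $p_1$ if necessary,
  \eqref{eq:u-limit} gives a time $t_1$ with
  $g(p_1,t_1)\leq\rho_s+2\eps$. Now let $\dot p=-\eps p^{2-\lambda}$
  with $p(t_1)=p_1$, and call again $G(t):=g(p(t),t)$. Then
  \begin{equation*}
    \dot G\leq(\rho_s+2\eps-G)\,\psi+C_\eps p,
  \end{equation*}
  so $G(t)\leq\rho_s+3\eps$ for all $t\geq t_1$. As
  $p(t)\sim((1-\lambda)\eps t)^{-\beta}$ and $g$ decreases in $p$, we
  obtain \eqref{eq:escape}.
\end{proof}

\section{Convergence to a self-similar profile}
\label{sec:selfsim}

We can now complete the proof of theorem \ref{thm:main}, assuming
proposition \ref{prp:unique}.

\begin{proof}[Proof of \eqref{eq:main2}]
  Take any sequence $t_n\to\infty$, and call $L_n:=t_n^\beta$. Let
  $\mu^n_t$ be the image of $x\,f_{t_nt}(dx)$ under $x\mapsto x/L_n$,
  seen as a measure on $[0,\infty)$, and set
  \begin{align*}
    g_n(p,t)&:=g(p/L_n,t_nt)=\int\frac{e_p(x)}{px}\,\mu^n_t(dx),\\
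    \psi_n(p,t)&:=t_n\psi(p/L_n,t_nt)
    =\int x^{\lambda-1}e_p(x)\,\mu^n_t(dx)\leq\rho\,p^{1-\lambda}.
  \end{align*}
  Both integrands are bounded and continuous on $[0,\infty)$. At $x=0$
  the first equals $1$ and the second vanishes. By proposition
  \ref{prp:flux}, for each $\eps$ and $p$ and all large $n$,
  \begin{equation}
    \label{eq:rescaled}
    \abs{\partial_tg_n+(g_n-\rho_s)\psi_n}
    \leq\eps\psi_n+C_\eps\,p\,t_n/L_n,
  \end{equation}
  and $t_n/L_n\to0$ because $\beta>1$. In particular the $g_n$ are
  equicontinuous in time.

  By lemma \ref{lem:tail} the measures $\mu^n_t$ are tight, and
  $\partial_p(pg_n)$ is their Laplace transform. So, along a
  subsequence, $\mu^n_t\to\mu_t$ weakly for every $t>0$, where $\mu_t$
  is weakly continuous in $t$, has total mass $\rho$, and satisfies
  $\mu_t((R,\infty))\leq CtR^{\lambda-1}$.

  From \eqref{eq:main1} we get $\mu_t(\{0\})\geq\rho_s$. From
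  \eqref{eq:escape},
  \begin{equation*}
    \mu_t(\{0\})\leq\lim_{n\to\infty}g_n(Pt^{-\beta},t)\leq\rho_s+3\eps
    \quad\text{ for every }\eps>0.
  \end{equation*}
  Hence $\mu_t=\rho_s\delta_0+\nu_t$, where $\nu_t$ has mass $m$ on
  $(0,\infty)$ and tends to $m\delta_0$ as $t\to0$. The functions
  $g_n-\rho_s$ and $\psi_n$ converge to the transforms $g$ and $\psi$ of
  $x^{-1}\nu_t$, and \eqref{eq:rescaled} shows that these satisfy
  \eqref{eq:smol}. Therefore $(m^{-1}\nu_{t/m})_{t>0}$ belongs to $\cE$.
  By proposition \ref{prp:unique}, $\nu_1$ is the image of $m\nu_*$
  under $x\mapsto m^\beta x$. The limit does not depend on the
  subsequence, which proves \eqref{eq:main2}.
\end{proof}

\section{Uniqueness of the profile}
\label{sec:unique}

In this section we prove proposition \ref{prp:unique}. We assume that
$\cE$ is not empty, and identify its elements with their transforms
$\phi$. All constants are uniform over $\cE$ unless stated otherwise,
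and a prime denotes a derivative in $p$. The set $\cE$ is invariant
under the scaling
\begin{equation}
  \label{eq:scaling}
  \phi(p,t)\mapsto\sigma\,\phi(p/\sigma,\sigma^{1-\lambda}t),
  \qquad\sigma>0.
\end{equation}
We write $M_r(t):=\int x^r\,df_t$, and we use the identity
\begin{equation}
  \label{eq:power}
  x^r=c_r\int_0^\infty e_q(x)\,q^{-1-r}\,dq
  \qquad(0<r<1),
\end{equation}
where $c_r$ is a positive constant.

\subsection{Moment estimates}

\begin{lem}
  \label{lem:moments}
  There is $\kappa\in(1-\lambda,1)$ such that, with
  $\gamma_0:=1-(1-\lambda)/\kappa\in(0,\lambda)$,
  \begin{equation}
    \label{eq:moments}
    \phi(p,t)\leq C\,p^{\gamma_0}\,t^{-1/\kappa},
    \qquad
    M_r(t)\leq C_r\,t^{(r-1)\beta}\quad\text{ for all } r>\gamma_0.
  \end{equation}
\end{lem}

\begin{proof}
  \textbf{Moments of order $r>1$.} Fix $t$, and let $Y$ be the product
  of a random variable of law $\nu_t$ and an independent one which is
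  uniform on $[0,1]$. Then $\mathbb Ee^{-pY}=g(p,t)$ and
  $\mathbb EY^k=M_{1+k}(t)/(1+k)$. Equation \eqref{eq:smol} and
  $g(p,0+)=1$ give
  \begin{equation*}
    g(p,t)=\exp\Big(-\int e_p\,dN\Big),
    \qquad N(dx):=\int_0^tx^\lambda f_{t'}(dx)\,dt'.
  \end{equation*}
  So $Y$ has the law of the sum of the points of a Poisson process with
  intensity $N$. By subadditivity, $\mathbb EY^k\leq\int x^kdN$ for
  $k\leq1$. By Rosenthal's inequality,
  $\mathbb EY^k\leq C_k\big(\int x^kdN+(\int x\,dN)^k\big)$ for
  $k\geq1$. Since $\int x^kdN=\int_0^tM_{k+\lambda}$, the bound on $M_r$
  for all $r\in[1,r_0]$ implies the bound for $r=r_0+1-\lambda$, and
  then for all $r\in[1,r_0+1-\lambda]$ by Hölder's inequality. Starting
  from $M_1=1$, we obtain it for all $r\geq1$. We also record that
  \begin{equation}
    \label{eq:M2}
    M_2(t)=2\,\mathbb EY=2\int_0^tM_{1+\lambda}(t')\,dt'.
  \end{equation}

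  \medskip\noindent
  \textbf{Moments of order $r>\lambda$.} Along
  $\dot p=-\eps p^{2-\lambda}$, equations \eqref{eq:slope} and
  \eqref{eq:smol} give $\dot G\leq(\eps-G)\psi$ for $G=g(p(t),t)$. Start
  this curve at time $t/2$ from a $p$ so large that $G\leq\eps$, which
  is possible since $\nu_{t/2}$ has no mass at $0$. We find that
  $g(p,t)\leq\eps$ whenever $p^{\lambda-1}\leq(1-\lambda)\eps t/2$. Thus
  $\phi\leq\min\{p,Cp^\lambda/t\}$, and \eqref{eq:power} gives the bound
  on $M_r$ for $\lambda<r<1$. In particular, the measures $\nu_1$ are
  uniformly tight on $(0,\infty)$, so $\psi(1,1)\geq1/C$.

  \medskip\noindent
  \textbf{Moments of order $r>\gamma_0$.} The weak form of
  Smoluchowski's equation holds for the test function
  $e_pe_q=e_p+e_q-e_{p+q}$, and
  $\abs{\chi_{e_pe_q}(x,y)}\leq Cpx\min\{1,qy\}$ for $x\leq y$. As
  $M_{2\lambda}$ is locally bounded, we can integrate in $q$ by
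  \eqref{eq:power} and use the test function $\varphi=x^\lambda e_p$.
  For it,
  \begin{align*}
    \chi_\varphi
    &=\big((x+y)^\lambda-x^\lambda\big)e_p(x)
    +\big((x+y)^\lambda-y^\lambda\big)e_p(y)
    -(x+y)^\lambda e_p(x)e_p(y)\\
    &\geq-\big(x^\lambda+y^\lambda-(x+y)^\lambda\big)\,e_p(x)e_p(y).
  \end{align*}
  The quotient
  $(x^\lambda+y^\lambda)(x^\lambda+y^\lambda-(x+y)^\lambda)/(xy)^\lambda$
  is a continuous function of $x/y\in(0,1]$. It is less than $2$, and it
  tends to $1$ as $x/y\to0$. So it is at most $2\kappa$ for some
  $\kappa\in(1-\lambda,1)$, and
  \begin{equation*}
    \partial_t\psi\geq-\kappa\,\psi^2 .
  \end{equation*}
  Hence $\psi(1,t)\geq1/(C+\kappa t)$ for $t\geq1$, and \eqref{eq:smol}
  gives $\phi(1,t)\leq Ct^{-1/\kappa}$. This bound is trivial for
  $t\leq1$. The first estimate in \eqref{eq:moments} follows from it by
  \eqref{eq:scaling}, and the second then follows from \eqref{eq:power}.
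\end{proof}

By this lemma, every sequence in $\cE$ has a subsequence which converges
to an element of $\cE$, locally uniformly in $t>0$, with convergence of
all moments of order greater than $\gamma_0$.

\subsection{A maximum principle}

Define
\begin{equation*}
  \cA h(p):=c_\lambda\int_0^\infty\big(h(p+q)-h(p)\big)\,q^{-1-\lambda}\,dq .
\end{equation*}
This operator commutes with $\partial_p$, and by homogeneity
$\cA(ph')=p(\cA h)'+\lambda\cA h$. For $\phi\in\cE$ we set
\begin{equation}
  \label{eq:Gamma}
  H:=\cA\phi=\int x^\lambda e^{-px}\,df_t,
  \qquad
  \theta:=\frac{p\,\phi'}{\phi},
  \qquad
  \Gamma:=\theta-\frac{\theta'H}{H'} .
\end{equation}
These functions are smooth for $p\geq0$ and analytic for $p>0$, with
$H>0$, $H'<0$ and $\theta(0)=1$. They depend continuously on
$\phi\in\cE$, and $\psi=M_\lambda-H$. The quantity $\Gamma$ does not
change if $\phi$ is multiplied by a constant, and it is only dilated if
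$\phi$ is dilated. For any number $\gamma$,
\begin{equation}
  \label{eq:V}
  \Big(\frac{\theta-\gamma}{H}\Big)'=\frac{\abs{H'}}{H^2}\,(\Gamma-\gamma).
\end{equation}
For a self-similar solution one has $1-\theta=(1-\lambda)t\psi$, so
$\Gamma$ is constant. We show that the extreme values of $\Gamma$ are
attained in the same way.

\begin{lem}
  \label{lem:max}
  Let $\gamma$ be either the supremum or the infimum of $\Gamma(p,t)$
  over all $\phi\in\cE$, $p\geq0$ and $t>0$. Then $\gamma$ is finite,
  and there are $\phi\in\cE$ and $t>0$ such that
  $\Gamma(\cdot,t)\equiv\gamma$.
\end{lem}

\begin{proof}
  We treat the supremum. For the infimum one changes the sign of the
  function $V$ below.

  \medskip\noindent
  \textbf{First step: adding the time $t=\infty$.} For $\phi\in\cE$,
  define
  \begin{equation*}
    \Phi:=\phi\,\exp\int_1^tM_\lambda,
    \qquad
    \tau:=\int_1^t\exp\Big(-\int_1^{t'}M_\lambda\Big)dt',
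    \qquad
    \tilde H:=\cA\Phi .
  \end{equation*}
  Then \eqref{eq:smol} becomes $\partial_t\log\Phi=H$ or, in the new
  time,
  \begin{equation}
    \label{eq:Phi}
    \partial_\tau\Phi=\Phi\,\tilde H .
  \end{equation}
  The functions $\theta$ and $\Gamma$ can be computed from $\Phi$ in
  place of $\phi$. For $t\geq1$ we have
  $d\tau/dt\leq\phi(1,t)/\phi(1,1)$, so by \eqref{eq:moments} $\tau$ has
  a finite limit $\tau_*$ as $t\to\infty$. For
  $0<\delta<\lambda-\gamma_0$,
  \begin{equation}
    \label{eq:H-decay}
    H(p,t)\leq Cp^{-\delta}M_{\lambda-\delta}(t)
    \leq Cp^{-\delta}t^{-1-\delta\beta}.
  \end{equation}
  Hence, for each $p>0$, $\Phi$ increases to a finite limit as
  $\tau\to\tau_*$, and
  \begin{equation}
    \label{eq:Phi-growth}
    \Phi(p,\tau)\leq Cp^{\gamma_0}
    \quad\text{ for } p\geq1,\ 0\leq\tau\leq\tau_*.
  \end{equation}
  Each $\Phi(\cdot,\tau)$ is a Bernstein function. Pointwise convergence
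  of such functions implies local uniform convergence of all their
  derivatives on $(0,\infty)$, and
  $\abs{\partial_p^k\Phi}\leq C_kp^{-k}\Phi$. By \eqref{eq:Phi-growth},
  $\tilde H$ is therefore continuous up to $\tau_*$ with all its
  $p$-derivatives, and $\tilde H\leq Cp^{\gamma_0-\lambda}$ for
  $p\geq1$. Equation \eqref{eq:Phi} holds up to $\tau_*$ for $p>0$, and
  one may apply $\partial_p$ and $\cA$ to it.

  The limit $\Phi(\cdot,\tau_*)$ is not constant. Indeed,
  $x^{1+\lambda}\leq x+x^2$ gives $\tilde H'\geq\Phi''-\Phi'$, so
  \begin{equation*}
    \partial_t\Phi'\geq\Phi H'=\phi\tilde H'\geq\phi\,(\Phi''-\Phi').
  \end{equation*}
  Along $\dot p=-\phi(p,t)$ this reads
  $\frac{d}{dt}\Phi'\geq-\phi\,\Phi'$. Since
  $\int_1^\infty\phi(2,t)\,dt<\infty$, such a curve started from $p=2$
  at a late time stays in $[1,2]$, and $\Phi'$ stays bounded below on
  it. Being nonconstant and sublinear, $\Phi(\cdot,\tau_*)$ has
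  $\tilde H>0$ and $\tilde H'<0$. So $\Gamma$ extends continuously to
  $p>0$, $\tau=\tau_*$.

  \medskip\noindent
  \textbf{Second step: the supremum is attained.} Take a maximizing
  sequence $(\phi_n,p_n,t_n)$. By \eqref{eq:scaling} we may assume that
  either $t_n=1$ and $p_n\leq1$, or $p_n=1$ and $t_n\geq1$. Along a
  subsequence, $\phi_n\to\phi\in\cE$, $p_n\to p_0$ and
  $t_n\to t_0\in[1,\infty]$. If $t_0=\infty$, then
  \begin{equation*}
    \Phi_n(p,t_n)=\phi_n(p,1)\exp\int_1^{t_n}H_n(p,t)\,dt
  \end{equation*}
  converges to $\Phi(p,\tau_*)$ by \eqref{eq:H-decay}, with the uniform
  bound \eqref{eq:Phi-growth}. In all cases, $\gamma$ is the value of
  $\Gamma$ for $\phi$ at a point $(p_0,\tau_0)$, and $p_0=1$ if
  $\tau_0=\tau_*$. In particular, $\gamma$ is finite.

  \medskip\noindent
  \textbf{Third step: rigidity.} Call $V:=(\theta-\gamma)/\tilde H$. By
  \eqref{eq:V}, $V'\leq0$ everywhere and $V'(p_0,\tau_0)=0$. Hence
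  $\partial_\tau V'(p_0,\tau_0)\geq0$. From \eqref{eq:Phi},
  \begin{equation*}
    \partial_\tau\tilde H=\cA(\Phi\tilde H),
    \qquad
    \partial_\tau\theta=p\tilde H'=\cA(\Phi\theta)-\lambda\tilde H,
  \end{equation*}
  and so
  \begin{equation}
    \label{eq:V-eq}
    \partial_\tau V
    =\frac{\cA(\Phi\tilde HV)-V\cA(\Phi\tilde H)}{\tilde H}+\gamma-\lambda .
  \end{equation}
  At time $\tau_0$, call $W:=\Phi\tilde H\,(V-V(p_0))$. Then
  $W(p_0)=W'(p_0)=0$, $W\leq0$ on $[p_0,\infty)$, and
  $W=O(p^{\gamma_0})$ at infinity. The quotient in \eqref{eq:V-eq} does
  not change if we subtract the constant $V(p_0)$ from $V$.
  Differentiating at $p_0$ and integrating by parts in $\cA W'$, we get
  \begin{align*}
    \partial_\tau V'(p_0,\tau_0)
    &=\frac{\cA W'}{\tilde H}+\frac{|\tilde H'|\,\cA W}{\tilde H^2}\\
    &=\frac{c_\lambda}{\tilde H}\int_0^\infty W(p_0+q)
    \Big(\frac{1+\lambda}{q}+\frac{|\tilde H'|}{\tilde H}\Big)
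    q^{-1-\lambda}\,dq,
  \end{align*}
  with $\tilde H$, $\tilde H'$ evaluated at $p_0$. This is strictly
  negative unless $W$ vanishes on $[p_0,\infty)$. So $V(\cdot,\tau_0)$
  is constant on $[p_0,\infty)$. If $\tau_0<\tau_*$, the lemma follows
  from analyticity and \eqref{eq:V}.

  \medskip\noindent
  \textbf{Fourth step: the case $\tau_0=\tau_*$.} For $p\geq1$, call
  \begin{equation*}
    U(p,\tau):=V(p,\tau)-V(1,\tau_*)-(\gamma-\lambda)(\tau-\tau_*).
  \end{equation*}
  Then $U(\cdot,\tau_*)=0$, $U$ is nonincreasing in $p$, and by
  \eqref{eq:V-eq}
  \begin{equation*}
    \partial_\tau U(p)=\frac{c_\lambda}{\tilde H(p)}\int_0^\infty
    (\Phi\tilde H)(p+q)\,\big(U(p+q)-U(p)\big)\,q^{-1-\lambda}\,dq\leq0 .
  \end{equation*}
  Hence $U\geq0$. For $1\leq a\leq3$ it follows that
  \begin{equation*}
    \int_a^3\big(U(p)-U(p+q)\big)\,dp\leq\min\{q,2\}\,U(a).
  \end{equation*}
  As $\Phi\tilde H\leq Cp^{\gamma_0}$, we get
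  $\int_a^3\partial_\tau U\,dp\geq-C_1U(a,\tau)$ for $\tau$ near
  $\tau_*$, with a constant $C_1>0$ which may depend on $\phi$. Choosing
  $a(\tau):=1+C_1(\tau_*-\tau)$, we see that $\int_{a(\tau)}^3U\,dp$ is
  nondecreasing in $\tau$. It is nonnegative and vanishes at $\tau_*$,
  so it vanishes at some $\tau<\tau_*$. At that time $V$ is constant on
  an interval, and we conclude as in the third step.
\end{proof}

\subsection{Comparison of profiles}

The first half of the next proof is an instance of the sliding method
\cite{BN91}. The second half shows that a profile is determined by its
leading behavior at small sizes, and is a counterpart for transforms of
the partial uniqueness theorem in \cite{CM11}.

\begin{lem}
  \label{lem:profiles}
  Let $\phi_1$, $\phi_2$ be the values of two elements of $\cE$ at two
  fixed times, and suppose that $\Gamma_i\equiv\gamma_i$ is constant for
  $i=1,2$. Then $\gamma_1=\gamma_2$, and
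  $\phi_1(p)=\phi_2(\sigma p)/\sigma$ for some $\sigma>0$.
\end{lem}

\begin{proof}
  By \eqref{eq:V}, $\theta_i=\gamma_i+k_iH_i$ for some constants $k_i$.
  Hence $\theta_i\to\gamma_i$ at infinity, and
  $0\leq\gamma_i\leq\gamma_0$ by \eqref{eq:moments}. As $\theta_i(0)=1$,
  we have $k_i>0$ and $\theta_i'<0$ on $[0,\infty)$. Below we allow
  ourselves to dilate $\phi_i$ and to multiply it by constants, which
  preserves these properties.

  Suppose that $\gamma_1>\gamma_2$. The function
  $\theta_1^{-1}(\theta_2(p))/p$ is defined on the bounded interval
  where $\gamma_1<\theta_2(p)<1$. It has a positive finite limit at
  $p=0$ and tends to infinity at the other end, so it attains a positive
  minimum at some $p_0\geq0$. After dilating $\phi_1$ by this minimum,
  we have $\theta_1\geq\theta_2$ everywhere, and $\theta_1=\theta_2$ and
  $\theta_1'=\theta_2'$ at $p_0$. Then $\phi_1/\phi_2$ is nondecreasing,
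  and we normalize it to be $1$ at $p_0$. On $[p_0,\infty)$ we then have
  $\phi_1\geq\phi_2$ and $\phi_1'\geq\phi_2'$, with equalities at $p_0$.
  Since $H_i=\cA\phi_i$ and $H_i'=\cA\phi_i'$, this gives
  \begin{equation*}
    H_1\geq H_2>0,\qquad H_2'\leq H_1'<0
    \quad\text{ at } p_0 .
  \end{equation*}
  Now $\gamma_i=\theta_i-\abs{\theta_i'}H_i/\abs{H_i'}$ at $p_0$, so
  $\gamma_1\leq\gamma_2$, a contradiction. By symmetry,
  $\gamma_1=\gamma_2=:\gamma$.

  Next, normalize so that $k_i=1$. As $H_i=O(p^{\gamma_0-\lambda})$, the
  quotient $p^{-\gamma}\phi_i$ has a finite positive limit at infinity.
  The change $\phi_i\mapsto\sigma^{-\lambda}\phi_i(\sigma\,\cdot)$ keeps
  $k_i=1$ and multiplies this limit by $\sigma^{\gamma-\lambda}$, so we
  can make it equal to $1$. Then
  \begin{equation}
    \label{eq:volterra}
    \phi_i(p)=p^\gamma\exp\Big(-\int_p^\infty\cA\phi_i(r)\,\frac{dr}r\Big).
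  \end{equation}
  Call $w:=\phi_1-\phi_2$ and
  $d(p):=\sup_{r\geq p}r^{-\gamma}\abs{w(r)}\leq1$. For $q>0$,
  \begin{equation*}
    \int_p^\infty\big(w(r+q)-w(r)\big)\frac{dr}r
    =\int_{p+q}^\infty\frac{q\,w(r)}{r(r-q)}\,dr
    -\int_p^{p+q}\frac{w(r)}r\,dr .
  \end{equation*}
  The right hand side is at most $d(p)\,p^\gamma h(q/p)$ in absolute
  value, where $h(v)=O(v)$ as $v\to0$ and $h(v)=O(v^\gamma\log v)$ as
  $v\to\infty$. Integrating against $q^{-1-\lambda}$ and using
  \eqref{eq:volterra}, we find that
  $d(p)\leq Cp^{\gamma-\lambda}d(p)$. So $w$ vanishes for large $p$, and
  everywhere by analyticity.

  Thus the original $\phi_1$ is a multiple of a dilation of the original
  $\phi_2$. The multiple is fixed by $\phi_1'(0)=\phi_2'(0)=1$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prp:unique}]
  By lemmas \ref{lem:max} and \ref{lem:profiles}, the supremum and the
  infimum of $\Gamma$ coincide. So $\Gamma$ is constant for every
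  element of $\cE$ at every time. By lemma \ref{lem:profiles} again,
  there is one measure $\nu$ such that, for each element of $\cE$,
  $\nu_t$ is the image of $\nu$ under $x\mapsto\sigma(t)x$ for some
  $\sigma(t)>0$. Equation \eqref{eq:M2} becomes
  $\sigma(t)=k\int_0^t\sigma^\lambda$, where $k>0$ depends only on
  $\nu$. Its only positive solution is
  $\sigma(t)=((1-\lambda)kt)^\beta$.
\end{proof}

\section{Growth law for other kernels}
\label{sec:other}

When the small clusters are already known to converge to the critical
equilibrium, the form of the kernel matters much less. In this section
we consider \eqref{eq:DCF} under hypothesis \ref{hyp:db}, with
$0\leq\lambda<1$ and $\rho_s$ given by \eqref{eq:rhos}. We replace
hypothesis \ref{hyp:coag} by the following one:

\begin{hyp}[General kernels]
  \label{hyp:general}
  It holds that $C^{-1}(i+j)^\lambda\leq a_{i,j}\leq C(i+j)^\lambda$,
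  and $a_{i+1,j}/a_{i,j}\to1$ as $i\to\infty$ for each $j$. Moreover,
  $a_{i,j}/K_\infty(i,j)\to1$ as $\min\{i,j\}\to\infty$, for some
  continuous function $K_\infty$ on $(0,\infty)^2$ which is homogeneous
  of degree $\lambda$.
\end{hyp}

\begin{thm}
  \label{thm:general}
  Let $c$ be a solution of mass $\rho=\rho_s+m$, with $m>0$, such that
  $c_i(t)\to\pi(i)$ for every $i$. Given $t_n\to\infty$, define
  $\mu^n_t$ as in section \ref{sec:selfsim}. Then, along a subsequence,
  $\mu^n_t\to\rho_s\delta_0+\nu_t$ weakly for every $t>0$. Here $\nu_t$
  has mass $m$ on $(0,\infty)$ and tends to $m\delta_0$ as $t\to0$, and
  $x^{-1}\nu_t$ solves Smoluchowski's equation with kernel $K_\infty$,
  for all $C^2$ test functions which vanish near $0$ and are affine near
  infinity.

  If $K_\infty=x^\lambda+y^\lambda$, then \eqref{eq:main2} holds, with
  $\nu_*(dx)=xe^{-x}dx$ when $\lambda=0$.
\end{thm}

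The assumption that $c_i(t)\to\pi(i)$ is the conclusion of the main
theorem of \cite{C07}. That theorem applies to the solution constructed
by truncation whenever $\pi$ is decreasing and the initial moments of
orders $2-\lambda$ and $1+\lambda$ are finite.

\begin{proof}
  Given $\eps>0$, choose $R_0$ with $\sum_{j>R_0}j\,\Pi(j)\leq\eps$. For
  each $j$ we have $b_{j,i-j}/a_{i,j}\to\pi(j)$ as $i\to\infty$. So for
  all large $i$ and $t$,
  \begin{equation}
    \label{eq:balance}
    \Big|\sum_{j\leq R_0}j\,a_{i,j}c_j(t)-B(i)\Big|\leq C\eps\,i^\lambda,
    \qquad
    \Big|\sum_{j\leq R_0}j\,c_j(t)-\rho_s\Big|\leq2\eps,
  \end{equation}
  and fragments larger than $R_0$ contribute at most $C\eps i^\lambda$
  to $B(i)$. Here $C$ does not depend on $\eps$.

  \medskip\noindent
  \textbf{First step: the scale.} With $u$ and $S$ as in section
  \ref{sec:critical}, for large $R$ and $t$ we have
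  \begin{align*}
    \partial_tu
    &\geq\sum_{i>R}c_i\Big(\sum_{j\leq R_0}j\,a_{i,j}c_j-B(i)
    +\frac12\sum_{j>R_0}\min\{j,R\}\,a_{i,j}c_j\Big)\\
    &\geq k\,(m-C\eps-u)\,S,
  \end{align*}
  for some $k>0$ independent of $\eps$. We have used that
  $\sum_{j>R_0}\min\{j,R\}c_j\geq m-u-2\eps$. Also,
  $-R^\lambda\partial_Ru\leq S$. Hence, along $\dot R=k\eps R^\lambda$,
  \begin{equation*}
    \frac{d}{dt}u(R(t),t)\geq k\,\big(m-(C+1)\eps-u\big)\,S .
  \end{equation*}
  For fixed $R$ we have $\lim_{t\to\infty}u(R,t)\geq m$. Starting the
  curve at a late time, we see that the mass beyond
  $R(t)\sim((1-\lambda)k\eps t)^\beta$ remains at least $m-(C+1)\eps$.
  Together with lemma \ref{lem:tail}, this shows that every weak limit
  of $\mu^n_t$ has the form $\rho_s\delta_0+\nu_t$ with $\nu_t$ as
  stated.

  \medskip\noindent
  \textbf{Second step: the equation.} Let $\varphi$ be a test function
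  which vanishes on $[0,2\delta]$. We use
  $\varphi_n(x):=L_n\varphi(x/L_n)$ in \eqref{eq:weak}, in the time
  scale $t_n$. Only reactions which involve a cluster of size
  $i\geq\delta L_n$ contribute, and
  \begin{equation*}
    t_n\sum_{i\geq\delta L_n}i^\lambda c_i\leq\rho\,\delta^{\lambda-1},
    \qquad
    \abs{\chi_{\varphi_n}(i,j)}\leq C\min\{i,j\}.
  \end{equation*}
  So $\int\varphi(x)x^{-1}\mu^n_t(dx)$ is Lipschitz in $t$, uniformly in
  $n$, and a subsequence of $\mu^n_t$ converges for all $t>0$.

  For $j\leq R_0$, both $\chi_{\varphi_n}(i,j)$ and
  $\chi_{\varphi_n}(j,i-j)$ equal $j\varphi'(i/L_n)+O(R_0^2/L_n)$. By
  \eqref{eq:balance}, coagulation with these small clusters cancels the
  whole fragmentation term, up to an error $O(\eps)+o(1)$. By the first
  step and \eqref{eq:balance}, the mass in $(R_0,\eta L_n]$ is $O(\eps)$
  for small $\eta$ and large $n$, so coagulation with clusters in this
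  range also contributes $O(\eps)$. The function
  $K_\infty\chi_\varphi/(xy)$ is bounded and continuous on
  $(0,\infty)^2$. Hence the remaining terms converge, up to $O(\eps)$,
  to
  \begin{equation*}
    \frac12\iint\frac{K_\infty\,\chi_\varphi}{xy}\,d\nu_t\,d\nu_t .
  \end{equation*}
  All these estimates hold locally uniformly in $t>0$, and letting
  $\eps\to0$ gives the equation.

  Finally, let $K_\infty=x^\lambda+y^\lambda$. We have
  $\chi_\varphi(x,y)=\int_0^x\int_0^y\varphi''(v+v')\,dv\,dv'$, so we
  may let $\varphi''$ increase to $p^2e^{-px}$ and obtain
  \eqref{eq:smol} by monotone convergence. For $\lambda>0$ we conclude
  by proposition \ref{prp:unique}. For $\lambda=0$ we have $\psi=\phi$
  and $\phi(p,0+)=mp$, so $\phi=mp/(1+mpt)$. This is the transform of
  the stated profile.
\end{proof}

\section{Appendix: Convergence to equilibrium}
\label{sec:appendix}

Here we prove theorem \ref{thm:db}. Apart from the use of
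\eqref{eq:main1}, the argument is of the same kind as those in
\cite{CdC94,LM03}.

Letting $x\to\infty$ in hypothesis \ref{hyp:db} shows that
$\pi\leq\Pi$, so $\pi$ is integrable. By \eqref{eq:H}, the family
$\{f_t\}$ is then bounded and weakly relatively compact in $L^1$. The
integrals $\iint I$ and $\iint J$ are both at most
$C\int(1+x)f_t\,dx$, and hence bounded in time. The inequality
$(I-J)\log(I/J)\geq4(\sqrt I-\sqrt J)^2$ and the Cauchy-Schwarz
inequality give
\begin{equation}
  \label{eq:W}
  \iint\abs{I-J}\,dx\,dy\leq C\sqrt{D(f_t)},
  \qquad
  \|f_t-f_{t'}\|_{L^1}\leq C\int_t^{t'}\sqrt D .
\end{equation}

Take $t_n\to\infty$. Since $D$ is integrable in time, there are
$t_n'\in[t_n,t_n+1]$ with $D(f_{t_n'})\to0$, and by \eqref{eq:W} it is
enough to study $f_n:=f_{t_n'}$. Along a subsequence, $f_n$ converges
weakly in $L^1$ to some $f_*$. On bounded sets of $E^2$, the
corresponding $I$ and $J$ converge weakly in $L^1$ to those of $f_*$.
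By \eqref{eq:W}, $h:=f_*/\pi$ satisfies $h(x+y)=h(x)h(y)$ almost
everywhere. As $h$ is nonnegative and locally integrable, $h(x)=z^x$
for some $z\geq0$. By \eqref{eq:main1} the mass of $f_*$ is
$\min\{\rho,\rho_s\}$. This determines $z\in(0,1]$, so $f_*=f^{eq}$.

To see that the convergence is strong, note that by \eqref{eq:W}
\begin{equation*}
  f_n(x)\int_{y\leq1}K(x,y)f_n(y)\,dy-\int_{y\leq1}b(x,y)f_n(x+y)\,dy\to0
  \quad\text{ in } L^1.
\end{equation*}
By weak convergence, both integrals converge for every $x$ to the
corresponding ones for $f^{eq}$, and the first limit is positive. Hence
$f_n\to f^{eq}$ almost everywhere along a subsequence, and then in
$L^1$ by Vitali's theorem. As the sequence $t_n$ was arbitrary,
$f_t\to f^{eq}$ in $L^1$. If $\rho\leq\rho_s$, then $f_t$ and $f^{eq}$
have the same mass, and Scheffé's lemma gives
$\int x\abs{f_t-f^{eq}}dx\to0$. \qed

\end{document}
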